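\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\Oo}{O}
\DeclareMathOperator{\PGO}{PGO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sn}{Sn}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\IM}{Im}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathbf{R}}

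\title{Serre's injectivity question and the norm principle\\ for type $D_n$ with $n$ odd}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We answer Serre's injectivity question positively, over any field, for all connected reductive groups whose Dynkin diagram has only components of type $A_n$, $B_n$, $C_n$, $G_2$, or $D_n$ with $n$ odd. Non-trialitarian components $D_n$ with $n$ even are allowed as well when the underlying central simple algebra has index at most $2$. The main step is the norm principle for groups of skew-hermitian forms over quaternion algebras. We identify Bhaskhar's scalar obstruction with an explicit reduced norm, and show that it is a spinor norm by intersection theory on the product of an involution variety and a conic.
\end{abstract}

\section{Introduction}

Let $k$ be a field. This paper is about the following question.

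\begin{question}[Serre, \cite{SE}, p.~233]
Suppose that $G$ is a connected linear algebraic $k$-group and that $L_1,\ldots,L_r$ are finite extensions of $k$ whose degrees have greatest common divisor $1$. Does the restriction map
\[\HH^1(k,G)\to\prod_{i=1}^r\HH^1(L_i,G)\]
have trivial kernel?
\end{question}

Building on work of Bayer-Fluckiger and Lenstra (\cite{BL}), Black (\cite{JB}) gave a positive answer for simply connected and adjoint groups of classical type in characteristic not $2$. Bhaskhar (\cite{NB}, Thm 1.2) extended this to all reductive groups with components of type $A_n$, $B_n$ and $C_n$, using the norm principle of Barquero and Merkurjev (\cite{BM}). She reduced the case of non-trialitarian $D_n$ to the vanishing of a scalar obstruction, defined up to spinor norms.

Groups of that type come from central simple algebras $A$ of degree $2n$ with orthogonal involution. For split $A$, that is, for quadratic forms, Bhaskhar, Chernousov and Merkurjev (\cite{BCM}) showed that the norm principle passes from residue fields to complete discretely valued fields. Scavia (\cite{SC}) has recently proved it for all quadratic forms in characteristic not $2$, and so added the factors $\Spin(q)$ to Bhaskhar's theorem. For $A$ of index $2$, Soofiani (\cite{SO}) obtained the analogue of the reduction of \cite{BCM}. We settle the case of index $2$ over all fields. This covers every group of type $D_n$ with $n$ odd.

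\begin{theorem}\label{main}
Let $k$ be any field and let $G$ be a connected reductive $k$-group. Assume that each component of its Dynkin diagram is of type $A_n$, $B_n$, $C_n$, $G_2$, or $D_n$ with $n$ odd. Then Serre's question has a positive answer for $G$, and the restriction map is in fact injective.
\end{theorem}

We prove a more general statement. Write the simply connected cover of the derived subgroup $G'$ as $G^{sc}=\prod_j R_{k_j/k}(G_j)$, with $k_j/k$ finite separable and $G_j$ absolutely almost simple. We call $G_j$ \textit{quaternionic} if it is the spinor group of a central simple algebra $A$ of degree $2n\geq 8$ and index at most $2$, with an orthogonal involution (a quadratic pair in characteristic $2$). The index of an algebra with such an involution is a power of $2$ dividing the degree. So for odd $n\geq5$ every $G_j$ of type $D_n$ is quaternionic (\cite{KMRT}, \S26).

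\begin{theorem}\label{general}
Let $k$ be any field and let $G$ be a connected reductive $k$-group. Assume that each $G_j$ is of type $A_n$, $B_n$, $C_n$ or $G_2$, or is quaternionic, or is quasi-split and not of type $E_8$. Then Serre's question has a positive answer for $G$.
\end{theorem}

Both theorems rest on the following norm principle.

\begin{theorem}\label{norm}
Let $k$ be any field and let $G$ be a connected reductive $k$-group. Assume that each $G_j$ of type $D_n$ $(n\geq4)$, $E_6$ or $E_7$ is quaternionic or quasi-split. Then for every homomorphism $f:G\to T$ to a commutative linear algebraic $k$-group and every finite separable extension $L/k$,
\[\N_{L/k}\bigl(f(G(L))\bigr)\subseteq f(G(k)).\]
\end{theorem}

What is new here is the case of the quaternionic factors. Characteristic $2$, type $G_2$ and the quasi-split factors (compare \cite{NB}, Thm 1.3) are added by standard arguments. We make no claim about algebras of index at least $4$, or about trialitarian groups and groups of type $F_4$, $E_6$, $E_7$, $E_8$ beyond what is stated above.

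Section 2 contains the reduction to characteristic $0$ and two lemmata. In Section 3, we reduce the three theorems to a single property of spinor groups. In Section 4, we compute the scalar obstruction to this property for a quadratic extension. In the final section, we show that it vanishes in index at most $2$. Like Scavia, we replace a similitude by a self-adjoint one. In our setting the replacement is made over the function field of a conic, and the work lies in returning from the conic to the base field.

\section{Preliminaries}

Reductive groups are connected. As in \cite{NB}, we say that $G$ satisfies $SQ$ if Serre's question has a positive answer for it. We use Chow groups as in \cite{F}.

\subsection{Reduction to characteristic $0$}

We recall the usual lifting argument (compare \cite{NB}, \S2.1). Let $k$ have positive characteristic, and let $R$ be a complete discrete valuation ring with residue field $k$ and fraction field $K$ of characteristic $0$. The group $G$ lifts to a reductive $R$-group $\mathcal G$, unique up to isomorphism, and torsors under smooth affine $R$-groups lift (\cite{SGA}, XXIV, 1.21 and 8.1).

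The group $\mathcal G_K$ inherits the hypotheses of Theorems \ref{general} and \ref{norm}. Indeed the fields $k_j$ lift to unramified extensions, Borel subgroups lift by Hensel's lemma, and algebras with quadratic pair lift because they correspond to $\PGO_{2n}$-torsors. An Azumaya algebra over a complete local ring is determined by its reduction, so a matrix algebra over a quaternion algebra lifts to one of the same kind.

By a theorem of Nisnevich (\cite{N}; see \cite{GU}), a torsor under a reductive $R$-group is trivial if it has a $K$-point. Every finite extension $L_i/k$ is the residue field extension of some $K_i/K$ of the same degree, as one sees by lifting minimal polynomials. If a $G$-torsor has an $L_i$-point, its lift has a $K_i$-point by smoothness. Hence $SQ$ for $\mathcal G_K$ implies $SQ$ for $G$.

For Theorem \ref{norm} it is enough to treat $\nu:G\to G/G'$, through which $f$ factors. Lift $L/k$ to an unramified extension $R_L/R$ and $g\in G(L)$ to $\tilde g\in\mathcal G(R_L)$. The fibre of $\mathcal G\to\mathcal G/\mathcal G'$ over the norm of $\nu(\tilde g)$ is a $\mathcal G'$-torsor. By the norm principle over $K$ it has a $K$-point. So it has an $R$-point, and hence a $k$-point.

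From now on all fields have characteristic $0$.

\subsection{Lemmata}

Let $X$ be a projective $k$-variety. For a field $F\supseteq k$, let $\NN(F)\subseteq F^*$ be the subgroup generated by the squares and by the groups $\N_{F'/F}(F'^*)$, where $F'/F$ is finite and $X(F')\neq\emptyset$. These subgroups are preserved by field extensions and by norms. If $X_F$ has a closed point of odd degree, then $\NN(F)=F^*$.

\begin{lemma}\label{specialize}
Let $W$ be a smooth integral $F$-variety and let $w\in W(F)$. If $f\in\NN(F(W))$ is a unit at $w$, then $f(w)\in\NN(F)$. If $X_{F(W)}$ has a closed point of odd degree, then so does $X_F$.
\end{lemma}

\begin{proof}
A regular system of parameters at $w$ reduces us to the same statements for a discrete valuation ring over $F$, with fraction field $K$, residue field $\kappa$ and uniformizer $\pi$. Let $K'/K$ be finite with $X(K')\neq\emptyset$. As $X$ is projective, it has a point over the residue field $\kappa_i$ of each extension of the valuation to $K'$. The formula $[K':K]=\sum e_i[\kappa_i:\kappa]$ gives the second claim. The tame symbols satisfy
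\[\partial\{\pi,\N_{K'/K}y\}=\prod_i\N_{\kappa_i/\kappa}\,\partial_i\{\pi,y\}.\]
So the homomorphism $f\mapsto\partial\{\pi,f\}$ maps $\NN(K)$ to $\NN(\kappa)$. On units it is the reduction map, which gives the first claim.
\end{proof}

\begin{lemma}\label{coflasque}
Every reductive $k$-group $G$ is the quotient of a reductive $k$-group $H$ by a central torus, in such a way that the following hold for all fields $F\supseteq k$ and all quadratic extensions $L/F$.
\begin{itemize}
\item[(a)] The map $H(F)\to G(F)$ is surjective.
\item[(b)] The varieties $H_F$ and $R_{L/F}(H_L)$ have trivial Picard group.
\item[(c)] Every invertible function on $R_{L/F}(H_L)$ is a constant times the norm of a character of $H_L$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a coflasque resolution (\cite{CT}, Prop 4.1). Thus the kernel of $H\to G$ is a quasi-trivial torus, $H'$ is simply connected, and the character lattice $\hat H$ satisfies $\HH^1(F,\hat H)=0$ for all $F$. The first property gives (a). By the second, $\Pic(H_F)=\HH^1(F,\hat H)$ (\cite{SA}, Lem 6.9). The same formula applies to the Weil restriction, whose character lattice is the induced one, so Shapiro's lemma gives (b). Part (c) is Rosenlicht's theorem that an invertible function on a connected group is a constant times a character.
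\end{proof}

\section{Serre's question and norm principles}

Let $\mu$ be the center of $G^{sc}$ and let $G^{ad}=G^{sc}/\mu$. For a field $F\supseteq k$, let $\Delta(F)$ be the image of the connecting homomorphism
\[\delta:G^{ad}(F)\to\HH^1(F,\mu).\]
It is also the kernel of $\HH^1(F,\mu)\to\HH^1(F,G^{sc})$. We say that $G^{sc}$ satisfies $NP$ if
\[\Cor_{L/k}\Delta(L)\subseteq\Delta(k)\quad\text{for all finite extensions }L/k.\]
This property is stable under products and, by Shapiro's lemma, under Weil restrictions. The next lemma is a form of the reductions in \cite{BM} and in (\cite{NB}, \S3).

\begin{lemma}\label{reduction}
Assume that $G^{sc}$ satisfies $NP$. Then the norm principle holds for every homomorphism from $G$ to a commutative group. If moreover $G^{ad}$ satisfies $SQ$, then so does $G$.
\end{lemma}

\begin{proof}
Let $Z$ be the center of $G$. For the first claim we may replace $G$ by the group $H$ in the proof of Lemma \ref{coflasque}, and so assume that $G'=G^{sc}$. It suffices to treat $\nu:G\to G/G'=Z/\mu$. Let $\partial:(Z/\mu)(F)\to\HH^1(F,\mu)$ be the connecting map. The fibre of $\nu$ over a point $t$ is the $G'$-torsor induced by $\partial t$. Hence
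\begin{equation}\label{fibre}
t\in\nu(G(F))\iff\partial t\in\Delta(F).
\end{equation}
Since $\partial$ takes norms to corestrictions, the first claim follows.

Now let $\xi\in\HH^1(k,G)$ be trivial over each $L_i$. Its image in $\HH^1(k,G^{ad})$ is trivial, so $\xi$ comes from some $z\in\HH^1(k,Z)$. The kernel of $\HH^1(F,Z)\to\HH^1(F,G)$ is the image of $\Delta(F)$. For $F=L_i$ it contains the restriction of $z$. By $NP$, for $F=k$ it contains $[L_i:k]z$ for all $i$. Being a subgroup, it contains $z$.
\end{proof}

We recall two known results.

\begin{theorem}[Black, \cite{JB}]\label{black}
An adjoint semisimple $k$-group satisfies $SQ$ if it has no factor of type $E_8$ and all its exceptional factors other than $G_2$, including the trialitarian ones, are quasi-split.
\end{theorem}

\begin{theorem}[Barquero--Merkurjev, \cite{BM}]\label{bm}
The norm principle holds for all homomorphisms from a reductive group without components $D_n$ $(n\geq4)$, $E_6$, $E_7$ to a commutative group.
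\end{theorem}

Embed $\mu$ in a quasi-trivial torus $Z$. For the group $(G^{sc}\times Z)/\mu$ the map $\partial$ in \eqref{fibre} is surjective. So Theorem \ref{bm} gives $NP$ for all the types it covers. If $G^{sc}$ is quasi-split, then $\mu$ lies in a quasi-trivial maximal torus, so that $\Delta(F)=\HH^1(F,\mu)$ and $NP$ holds again. Thus \textbf{it remains to prove $NP$ for quaternionic groups}.

\section{The scalar obstruction for (non-trialitarian) $D_n$}

\subsection{Preliminaries}

Let $A$ be a central simple $k$-algebra of degree $2n\geq8$ with an orthogonal involution $\sigma$. In this section its index is arbitrary. We omit $(A,\sigma)$ from the notation for the groups $\Spin$, $\Oo^+$, $\GO$ and $\GO^+$ of \cite{KMRT}. The multiplier of a similitude $g$ is $\lambda(g)=\sigma(g)g$. The map $\GO^+(F)\to\PGO^+(F)$ is surjective, and we regard $\delta$ as a map on $\GO^+(F)$.

Let $\Sn(F)\subseteq F^*$ be the group of spinor norms, which contains $F^{*2}$. The center $\mu$ of $\Spin$ is an extension of the center of $\Oo^+$ by the kernel of $\Spin\to\Oo^+$. This gives an exact sequence
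\[F^*/F^{*2}\xrightarrow{\ i\ }\HH^1(F,\mu)\xrightarrow{\ j\ }F^*/F^{*2},\]
in which we write the middle group additively. We use the following facts.
\begin{itemize}
\item[(F1)] The map $j\delta$ is the multiplier. On $\Oo^+(F)$, the map $\delta$ is $i$ composed with the spinor norm. For $\alpha\in F^*$, we have $i(\alpha)\in\Delta(F)$ if and only if $\alpha\in\Sn(F)$ (\cite{KMRT}, \S13; \cite{NB}, \S\S4.2--4.3).
\item[(F2)] The groups $\lambda(\GO^+(F))$ are preserved by norms (\cite{NB}, \S4.4).
\item[(F3)] The groups $\Sn(F)$ are preserved by norms. This is the norm principle of Gille and Merkurjev for $R$-trivial elements (\cite{GI}, \cite{ME}), which applies because $\Oo^+$ is rational.
\end{itemize}

From now on $X\subset\SB(A)$ is the involution variety of $(A,\sigma)$. Over a splitting field, $\sigma$ is adjoint to a quadratic form and $X$ is its quadric of isotropic lines, of dimension $2n-2$. If $X(F)\neq\emptyset$, then $A_F$ is split and the form is isotropic, so $\Sn(F)=F^*$. By (F3), for every $F$,
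\begin{equation}\label{NinSn}
\NN(F)\subseteq\Sn(F).
\end{equation}

We call $u\in\GO^+(F)$ \textit{regular} if it has $2n$ distinct eigenvalues. Then $F[u]$ is a $\sigma$-stable \'etale algebra of dimension $2n$, whose norm is the restriction of $\Nrd$.

\begin{lemma}\label{torus}
Let $u$ be regular and let $y\in F[u]^*$. Then $\Nrd(y)\in\NN(F)$, and $\sigma(y)y^{-1}$ is an element of $\Oo^+(F)$ with spinor norm $\Nrd(y)$.
\end{lemma}

\begin{proof}
The element $u$ lies in a maximal torus, so its eigenlines are spanned by a hyperbolic basis over $\bar F$. In particular they are isotropic. So $X$ has a point over each field factor of $F[u]$, which proves the first claim.

Pull back the cover $\Spin\to\Oo^+$ along the homomorphism $y\mapsto\sigma(y)y^{-1}$ from $R_{F[u]/F}\Gm$. An extension of a torus by $\mu_2$ is determined by its class in the geometric character lattice modulo $2$. In the diagonal coordinates $(y_1,y_1',\ldots,y_n,y_n')$ this class is $\prod y_i'/y_i$, which is congruent to $\Nrd(y)$.
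\end{proof}

\subsection{The obstruction for a quadratic extension}

For a quadratic extension generated by $\sqrt a$, we denote conjugation by a bar and put
\[\IM(y)=\frac{y-\bar y}{2\sqrt a}.\]

\begin{lemma}\label{formula}
Let $L=k(\sqrt a)$ and let $g\in\GO^+(L)$ have multiplier $\lambda$. Assume that $\IM g\in A$ is invertible. Then $x=(\IM g)^{-1}\IM(\bar\lambda g)$ lies in $\GO^+(k)$, and
\[\Cor_{L/k}\delta(g)=\delta(x)+i(\Nrd(\IM g)).\]
\end{lemma}

\begin{proof}
Let $W\subset R_{L/k}\GO^+$ be the open set where $\IM g$ is invertible. We first work at the generic point of $W_{\bar k}$, where $g$ and $\bar g$ are independent generic proper similitudes. Both $g$ and $u=g^{-1}\bar g$ are regular. From $\sigma(u)=(\bar\lambda/\lambda)u^{-1}$ we get
\[x=(1-u)^{-1}(\bar\lambda-\lambda u)=-\lambda u\cdot\sigma(1-u)(1-u)^{-1}.\]
So $x$ defines a morphism $W\to\GO^+$. By Lemma \ref{torus},
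\[\delta(x)=\delta(\bar g)-\delta(g)+i(\Nrd(1-u)).\]
The same lemma applied to $\sigma(g)g^{-1}=\lambda g^{-2}$ gives $2\delta(g)=i(\Nrd g)$. Hence
\[\delta(x)=\delta(g)+\delta(\bar g)+i(\Nrd(g-\bar g)).\]
The difference of the two sides of the required formula is a class in $\HH^1_{et}(W,\mu)$. We have shown that it vanishes at the generic point of $W_{\bar k}$, and so on $W_{\bar k}$. It therefore comes from $\HH^1(k,\mu)$. At the point $g=\sqrt a$ we have $\IM g=1$ and $x=a$, so the class is zero.
\end{proof}

Thus the scalar obstruction of (\cite{NB}, \S4.5) is $\Nrd(\IM g)$. The passage to arbitrary extensions is as in (\cite{BCM}, Thm 2.7).

\begin{lemma}\label{quadratic}
Assume that $\Nrd(\IM g)\in\Sn(k')$ whenever $k'/k$ is finite, $L/k'$ is quadratic, $g\in\GO^+(L)$ and $\IM g$ is invertible. Then $\Spin$ satisfies $NP$.
\end{lemma}

\begin{proof}
Multiplying $g\in\GO^+(L)$ by a general scalar in $L^*$ makes $\IM g$ invertible and does not change $\delta(g)$. So Lemma \ref{formula} gives $\Cor_{L/k'}\Delta(L)\subseteq\Delta(k')$ for all quadratic $L/k'$.

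Let $L/k$ be any finite extension and let $\xi\in\Delta(L)$. By (F1) and (F2), we can write $\Cor_{L/k}\xi=\delta(h)+i(\alpha)$ with $h\in\GO^+(k)$ and $\alpha\in k^*$. Let $k'$ be the fixed field of a Sylow $2$-subgroup in a Galois closure of $L/k$. Each factor of $L\otimes_kk'$ is a tower of quadratic extensions of $k'$. Hence the restriction of $\Cor_{L/k}\xi$ lies in $\Delta(k')$, and $\alpha\in\Sn(k')$ by (F1). As $[k':k]$ is odd, (F3) gives $\alpha\in\Sn(k)$.
\end{proof}

\section{Algebras of index at most $2$}

\begin{theorem}\label{key}
Assume that $\ind A\leq2$. Let $g$ be a proper similitude over a quadratic extension of $k$, with $\IM g$ invertible. Then $\Nrd(\IM g)\in\NN(k)$.
\end{theorem}

We shall study the divisor of $\Nrd(\IM g)$ on a parameter space $B$ for $g$. This divisor lifts to a cycle on $X\times B$. After taking the product with a conic $C$ and removing a divisor $D$, we can replace $g$ by a self-adjoint similitude, for which the cycle is negligible modulo $2$. The divisor $D$ does no harm because each of its two geometric components depends on only one of $g$ and $\bar g$.

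\subsection{The conic}

Write $A=M_n(Q)$ with $Q$ a quaternion algebra, and let $C$ be the conic of $Q$. On $C$ there is a vector bundle of rank $2$, geometrically $\mathcal O(1)^2$, whose sheaf of endomorphisms is $Q\otimes\mathcal O_C$. Let $\mathcal V$ be the sum of $n$ copies of it. Its sheaf of endomorphisms is $A\otimes\mathcal O_C$, and $\sigma$ is adjoint to a non-degenerate symmetric form $b$ on $\mathcal V$ with values in a line bundle $\mathcal L$. Put $V=\HH^0(C,\mathcal V)$, an $A$-module. Over $\bar k$ there is a quadratic space $(E,b)$ of dimension $2n$ such that
\[A=\End(E),\qquad \mathcal V=E\otimes\mathcal O(1),\qquad\mathcal L=\mathcal O(2),\qquad V=E\otimes\HH^0(\mathcal O(1)).\]

The variety $X\times C$ parametrizes isotropic lines in $\mathcal V$. Let $\mathcal I\subset\mathcal V$ be the tautological line bundle on it, of geometric bidegree $(-1,1)$. Let $\mathcal M\subset A\otimes\mathcal O_X$ be the line subbundle whose fibre at $\ell$ consists of the self-adjoint operators with image in $\ell$. On $X\times C$ we have
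\begin{equation}\label{square}
\mathcal M\cong\mathcal I^{\otimes2}\otimes\mathcal L^{-1}.
\end{equation}

Suppose that $X_{k(C)}$ has a closed point of odd degree. By Lemma \ref{specialize}, so does $X_{k'}$ for every finite splitting field $k'$ of $A$, and then $\NN(k')=k'^*$. Norms from such fields generate $\Nrd(A^*)$, so Theorem \ref{key} holds in this case. We therefore assume from now on that
\begin{equation}\label{evenindex}
\text{every closed point of $X_{k(C)}$ has even degree.}
\end{equation}

For $w=(w_1,\ldots,w_n)\in V^n$ and $c\in C$, put
\[\gamma(w,c)=\det\bigl(b(w_i(c),w_j(c))\bigr),\]
so that $\gamma(w,\cdot)$ is a section of $\mathcal L^{\otimes n}$. Where $\gamma(w,c)\neq0$, let $\rho(w,c)$ be the isometry which is $1$ on the span of the $w_i(c)$ and $-1$ on its orthogonal complement.

Fix a general $k$-point $w^0\in V^n$. The vectors $w_i^0(c)$ are linearly independent for every geometric point $c$, and the sections $\gamma(w^0,\cdot)$ and $b(w^0_1,w^0_1)$ are non-zero. Let $C^\circ\subset C$ be the complement of their zeros. Then $\mathcal L$ is trivial on $C^\circ$, and $X(k(p))\neq\emptyset$ for each closed point $p\notin C^\circ$. By \eqref{evenindex}, the zero scheme of $b(w^0_1,w^0_1)$ is the spectrum of a quadratic field $k(\sqrt{a_0})$. So $X$ has a point over this field.

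\subsection{Self-adjoint similitudes over the conic}

Let $Y$ be the variety of $s\in\GO$ with $\sigma(s)=s$ and $\Trd(s)=0$. Such an $s$ satisfies $s^2=\lambda(s)$. Over $\bar k$ it is a scalar times an isometry whose eigenspaces for $1$ and $-1$ both have dimension $n$. These isometries form one conjugacy class under $\Oo^+$. So $Y$ is homogeneous under $\Gm\times\Oo^+$, of dimension $n^2+1$.

Choose $H\to\GO^+$ as in Lemma \ref{coflasque}. We use the same letter for a point of $H$ and its image. For $x=(g,v)\in H\times V$, put $\theta=g+\sigma(g)$ and
\[w(x)=(v,\theta v,\ldots,\theta^{n-1}v),\qquad\gamma(x,c)=\gamma(w(x),c),\qquad s(x,c)=\rho(w(x),c)\,g.\]
Let $U\subset H\times V$ be the open set where $g$ is regular and $\gamma(x,\cdot)$ has $2n$ simple zeros. Let $J\subset U\times C$ be the divisor $\gamma=0$, which is finite \'etale over $U$. Put
\[\tilde J=\{(g,v,c,\ell)\in H\times V\times C\times X\ :\ g\ell=\ell,\ v(c)\perp\ell\}.\]
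The fibres of $\tilde J$ over $C\times X$ are products of a parabolic subgroup of $H$ and a hyperplane of $V$. Thus $\tilde J\to C$ is smooth with geometrically integral fibres.

Part (b) of the next lemma is a version in families of a known factorization of similitudes (\cite{VI}), which is also the starting point of \cite{SC}.

\begin{lemma}\label{J}
\begin{itemize}
\item[(a)] The set $U$ is non-empty, and the part of $\tilde J$ over $U$ projects isomorphically onto $J$.
\item[(b)] The morphism $s$ maps $(U\times C)\setminus J$ to $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
We work over $\bar k$. Let $g$ be regular, with a hyperbolic basis $e_1,e_1',\ldots,e_n,e_n'$ of eigenvectors. Then $\theta$ acts on the planes $E_i=\langle e_i,e_i'\rangle$ by distinct scalars. So the vectors of $w(x)$ are obtained from the components $v_i$ of $v$ in these planes by an invertible Vandermonde matrix. Up to a non-zero constant,
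\[\gamma(x,c)=\prod_{i=1}^n b(v(c),e_i)\,b(v(c),e_i').\]
As $v$ varies, the $2n$ factors are arbitrary linear forms in $c$. Hence $U\neq\emptyset$, and for $x\in U$ each zero of $\gamma(x,\cdot)$ belongs to exactly one eigenline. The projection in (a) is thus a bijective morphism of smooth varieties in characteristic $0$, and so an isomorphism.

Off $J$, the isometry $\rho(w(x),c)$ acts on $E_i$ as the reflection fixing $v_i(c)$. So $s(x,c)$ exchanges the lines $\langle e_i\rangle$ and $\langle e_i'\rangle$. It therefore has trace $0$ and square $\lambda(g)$, which gives (b).
\end{proof}

We now pass to a generic quadratic extension. Let $a$ be an indeterminate, and put $F=k(a)$ and $L=F(\sqrt a)$. For a $k$-variety $W$, write $\RR W=R_{L/F}(W_L)$. Over $L$ it becomes $W\times W$. We extend $X$ and $C$ to $F$ without changing notation. Put
\[B=\RR U,\qquad d=\dim B.\]
On $B\times C$ the section $\gamma$ has coefficients in $L$. Define
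\[D=\{\gamma\bar\gamma=0\},\qquad D_2=\{\gamma=\bar\gamma=0\},\qquad B'=(B\times C^\circ)\setminus D.\]
The finite morphism $(J\times U)_L\to D$ is an isomorphism over $D\setminus D_2$, since there the equation $\gamma=0$ can be solved for $\sqrt a$.

We have morphisms
\[g:B\to\RR\GO^+,\qquad s:B'\to\RR Y.\]
The first is smooth. The second is flat. Indeed, over $\bar F$ let the connected center of $H$ act on $U$ by multiplying $g$, and let $\Oo^+$ act by conjugation on $H$ and through $A$ on $V$. Two copies of these actions make $s$ equivariant, and they are transitive on $Y\times Y$. So flatness follows from generic flatness.

\subsection{Returning from the conic}

Regard $L(U)$ as a subfield of $L(B)=L(U\times U)$ by the first projection, and put
\[\Phi=\NN(F(B))\cdot\N_{L(B)/F(B)}\bigl(L(U)^*\bigr)\subseteq F(B)^*.\]
Since $\Pic B=0$, the subgroup $\dv\Phi\subseteq\Div B$ contains $2\Div B$. Since $\Pic U_L=0$, it contains the push-forward to $B$ of $Z\times U$ for every divisor $Z$ on $U_L$.

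Let $\pi:X\times B\times C\to B$ be the projection. Let $f$ be a non-zero rational function on a $d$-dimensional subvariety $W$ of $X\times B\times C$. Then $\pi_*\dv f$ is zero if $W$ does not dominate $B$, and is the divisor of the norm of $f$ otherwise (\cite{F}, Prop 1.4). This norm lies in $\NN(F(B))$, because $X$ has a point over $F(W)$. So we get a homomorphism
\[r:\CH^{2n-1}(X\times B\times C)=\CH_d(X\times B\times C)\to\Div B/\dv\Phi,\qquad r(\zeta)=\pi_*(c_1(\mathcal I)\cap\zeta).\]

Let $W$ be a smooth $F$-variety. We call a cycle of codimension $2n-1$ on $X\times W$ \textit{even} if it lies over a closed subset of $W$ of codimension at least $2$, and its fibre over each point of codimension $2$ has even degree. This fibre is a $1$-cycle on $X$, and its degree is taken geometrically in $\mathbb P(E)$. Pull-back along a flat morphism of smooth varieties preserves even cycles.

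\begin{lemma}\label{descent}
The map $r$ factors through $\CH^{2n-1}(X\times B')/2$, and it vanishes on the even cycles on $X\times B'$.
\end{lemma}

\begin{proof}
The target of $r$ is killed by $2$. Let $Z\subset B\times C$ be a subvariety of codimension at least $2$ and let $\zeta$ be a $d$-cycle on $X\times Z$. Since $C$ is a curve, $\dim Z\leq d-1$. If $\dim Z<d-1$, then $r(\zeta)=0$. If $\dim Z=d-1$, then $c_1(\mathcal I)\cap\zeta$ pushes forward to $-m[Z]$, where $m$ is the degree of the generic fibre of $\zeta$ over $Z$. So $r(\zeta)=0$ if $m$ is even. This shows that $r$ kills the closure of an even cycle. Note also that $m$ is always the degree of a zero-cycle on $X_{F(Z)}$.

By the localization sequence, it remains to prove $r(\zeta)=0$ for a prime cycle $\zeta$ lying over the complement of $B'$. There are three cases.

\textit{Case I: $\zeta$ lies over $W=B\times\{p\}$ with $p\notin C^\circ$.} The class $c_1(\mathcal I)\cap\zeta$ is represented by a cycle on $X\times W$, which pushes forward to a divisor on $W$. This divisor is principal by Lemma \ref{coflasque}. As $X$ has a point over $F(W)$, its push-forward to $B$ lies in $\dv\NN(F(B))$.

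\textit{Case II: $\zeta$ lies over $D$ but not over $D_2$.} Then $\zeta$ lifts to $X\times W$, where $W=(J\times U)_L$ is regarded as an $F$-variety. So $r(\zeta)$ is the push-forward of a divisor on $W$. The generic fibre of $W\to J_L$ has trivial Picard group. Hence this divisor is the sum of a principal divisor and a divisor pulled back from $J_L$. The first summand is treated as in Case I, since $X$ has a point over $k(J)$ by Lemma \ref{J}. The second pushes forward to a divisor $Z\times U$ on $B_L$, and from there into $\dv\Phi$.

\textit{Case III: $\zeta$ lies over $D_2$.} The scheme $D_2$ is the Weil restriction of $J_L$ along $C_L\to C_F$. By Lemma \ref{J} it is integral, of codimension $2$ in $B\times C$. Let $W$ be the Weil restriction of the generic fibre of $\tilde J\to C$ along the \'etale double cover
\[\operatorname{Spec}k(C)[\sqrt a,a^{-1}]\to\operatorname{Spec}k(C)[a,a^{-1}].\]
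Then $W$ is a smooth integral $k(C)$-variety with function field $F(D_2)$. It has a rational point: take $a=a_0$, $g=1$, $v=0$ and $\ell\in X(k(\sqrt{a_0}))$. By \eqref{evenindex} and Lemma \ref{specialize}, every zero-cycle on $X_{F(D_2)}$ has even degree. So $r(\zeta)=0$ by the first paragraph.
\end{proof}

\subsection{The cycle attached to a similitude}

Let $\mathcal Z\subset X\times\RR\GO$ be the closed subscheme defined by $(\IM g)\ell=0$. Over $\bar F$ it consists of the triples $(\ell,g,g')$ such that $g^{-1}g'$ fixes $\ell$ pointwise. The orbit of a non-zero isotropic vector has dimension $2n-1$, so $\mathcal Z$ is smooth of pure codimension $2n-1$. For a morphism $\varphi:W\to\RR\GO$ from a smooth variety, put
\[\kappa(\varphi)=(\mathrm{id}\times\varphi)^*[\mathcal Z]\in\CH^{2n-1}(X\times W).\]
In the next two lemmata we regard both $g$ and $s$ as morphisms on $B'$.

\begin{lemma}\label{divisor}
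The element $r(\kappa(g))$ is the class of $\dv\Nrd(\IM g)$.
\end{lemma}

\begin{proof}
The morphism $B\to\RR\GO^+$ is smooth and $\mathcal I$ has degree $1$ along $C$. So it suffices to show that the part of $\mathcal Z$ over $\RR\GO^+$ pushes forward to $\dv\Nrd(\IM g)$. Work over $\bar F$ and put $u=g^{-1}g'$. We must show that
\[\mathcal Z_1=\{(\ell,u)\in X\times\GO^+\ :\ u|_\ell=1\}\]
pushes forward to $\dv\det(1-u)$.

The stabilizer of an isotropic vector in $\GO^+$ is connected, so $\mathcal Z_1$ is irreducible. If $\lambda(u)\neq1$, every vector fixed by $u$ is isotropic. The divisor $\lambda(u)=1$ is irreducible and contains $-1$, so it is not a component of $\det(1-u)=0$. Hence the hypersurface $\det(1-u)=0$ is the image of $\mathcal Z_1$. At a diagonal $u$ having $1$ as a simple eigenvalue, $\det(1-u)$ has non-zero differential. Near such a point the line $\ell$ is unique. So the hypersurface is reduced and $\mathcal Z_1$ maps birationally onto it.
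\end{proof}

\begin{lemma}\label{homotopy}
We have $\kappa(s)=\kappa(g)$ in $\CH^{2n-1}(X\times B')$.
\end{lemma}

\begin{proof}
Let $O\subset B\times C^\circ\times\RR(V^n)$ be the open set of $(x,c,w)$ for which $\gamma(w,c)$ and its conjugate are non-zero. Define $\varphi:O\to\RR\GO$ by $\varphi(x,c,w)=\rho(w,c)g$. Since $\RR(V^n)$ is an affine space, localization and homotopy invariance show that $\kappa(\varphi)$ is the pull-back of a class $\eta$ on $X\times B\times C^\circ$.

Both $w=w(x)$ and $w=w^0$ are sections of $O$ over $B'$. Pulling back along them gives
\[\kappa(s)=\eta|_{X\times B'}=\kappa\bigl(\rho(w^0,c)g\bigr).\]
As $w^0$ is defined over $k$, we have $\IM(\rho(w^0,c)g)=\rho(w^0,c)\IM g$. So left multiplication by $\rho(w^0,c)$ preserves $\mathcal Z\times C^\circ$, and the last class is $\kappa(g)$.
\end{proof}

\subsection{The cycle attached to a self-adjoint similitude}

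The adjugate of a symmetric matrix of corank $1$ is a multiple of the square of a kernel vector. This fact, familiar from the construction of theta characteristics on determinantal curves, underlies the next lemma.

\begin{lemma}\label{selfadjoint}
Let $\iota:\RR Y\to\RR\GO$ be the inclusion. Modulo $2$ and modulo classes of the form $c_1(\mathcal M)\cap\eta$, the class $\kappa(\iota)$ is represented by an even cycle on $X\times\RR Y$.
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the projective line of the $F$-vector space $L$. Consider the reduced closed subscheme
\[\Sigma=\{(\ell,[m],s)\ :\ \IM(ms)\ell=0\}\subset X\times\mathbb P\times\RR Y,\]
and let $q:\Sigma\to X\times\RR Y$ be the projection, which is proper. Over $\bar F$ we write points of $\mathbb P$ as $[m:m']$ and points of $\RR Y$ as $(s,s')$, with multipliers $\lambda,\lambda'$. If $\ell=\langle e\rangle$, the equation of $\Sigma$ reads $mse=m's'e$. It forces $mm'\neq0$. Absorbing $m/m'$ into $s$, we get $\Sigma_{\bar F}\cong\Gm\times\Sigma_1$, where
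\[\Sigma_1=\{(\langle e\rangle,s,s')\in X\times Y\times Y\ :\ se=s'e\}.\]

\textit{Step 1: $\Sigma$ is geometrically integral and $\dim\Sigma=\dim\RR Y=2n^2+2$.}
Since $\Sigma_1$ is the inverse image of $\mathcal Z$, each of its components has dimension at least $2n^2+1$. Put $f=se=s'e$ and $Y_{e,f}=\{s\in Y:se=f\}$. The pairs $(e,f)$ of non-zero isotropic vectors, taken up to a common scalar, form three orbits under $\Gm\times\Oo^+$, where $\Gm$ scales $f$. They divide $\Sigma_1$ into three strata, with fibres $Y_{e,f}\times Y_{e,f}$.
\begin{itemize}
\item[(i)] $b(e,f)\neq0$. The orbit is open, of dimension $4n-3$. An element of $Y_{e,f}$ acts on the plane $\langle e,f\rangle$ by $e\mapsto f$, $f\mapsto\lambda e$. Its restriction $s_*$ to $\langle e,f\rangle^\perp$ is an arbitrary point of the analogue $Y_*$ of $Y$ for that space, and determines $\lambda$. So $Y_{e,f}\cong Y_*$ is irreducible of dimension $(n-1)^2+1$. The stratum is irreducible of dimension $2n^2+1$.
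\item[(ii)] $b(e,f)=0$ and $e,f$ are independent. The orbit has dimension $4n-4$. The condition $b(e,se)=0$ defines a proper closed subset of $X\times Y$, of dimension at most $n^2+2n-2$. So $\dim Y_{e,f}\leq n^2-2n+2$, and the stratum has dimension at most $2n^2$.
\item[(iii)] $f\in\langle e\rangle$. The orbit has dimension $2n-1$. The isotropic eigenlines of any $s\in Y$ form a variety of dimension $n-2$. So $\dim Y_{e,f}=n^2-n$, and the stratum has dimension $2n^2-1$.
\end{itemize}
Hence stratum (i) is dense in $\Sigma_1$, which proves the claim.

\textit{Step 2: $\kappa(\iota)$ is an integer multiple of $q_*(c_1(\mathcal O_{\mathbb P}(1))\cap[\Sigma])$.}
Let $T\subset\mathbb P$ be the chart $m=1+\tau\sqrt a$, with $1-a\tau^2\neq0$. Define $\varphi:T\times\RR Y\to\RR\GO$ by $\varphi(\tau,s)=ms$. The class $\kappa(\varphi)$ is represented by a cycle of dimension $\dim\RR Y$ on the inverse image $\Sigma|_T$ of $\mathcal Z$. By Step 1 it is a multiple of $[\Sigma|_T]$. Intersecting with the divisor $\tau=0$ gives the claim.

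\textit{Step 3: a divisor $\Theta$ on $\Sigma$.}
On $\Sigma$ the operator $\IM(ms)$ is self-adjoint and kills $\ell$. So its adjugate is a section $\varepsilon$ of $\mathcal M\otimes\mathcal O_{\mathbb P}(2n-1)$, which vanishes exactly where the kernel has dimension at least $2$. Let $\Lambda=\IM(m^2\lambda)$, a section of $\mathcal O_{\mathbb P}(2)$.

On stratum (i), the operator $s-s'$ sends $e$ to $0$ and $f$ to $(\lambda-\lambda')e$, and acts as $s_*-s_*'$ on $\langle e,f\rangle^\perp$. So on this stratum we have, up to local units,
\[\Lambda=\lambda-\lambda',\qquad\varepsilon=(\lambda-\lambda')\det(s_*-s_*').\]
The locus $\lambda=\lambda'$ in $Y_*\times Y_*$ is irreducible, because the points of $Y_*$ with multiplier $1$ form one orbit of a connected group. It contains the points $(s_*,-s_*)$, where the determinant is non-zero. In particular $\varepsilon$ and $\Lambda$ are non-zero, and we can form the Weil divisor
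\[\Theta=\dv\varepsilon-\dv\Lambda.\]

We claim that no component of $\Theta$ lies in $\{\Lambda=0\}$. On stratum (i) this follows from the formulas above. Stratum (iii) contains no divisor. In case (ii), choose a one-parameter subgroup $h_t$ of $\Oo^+$ with $h_te=e$ and $h_tf=tf$. Then $s\mapsto t^{-1}h_tsh_t^{-1}$ preserves $Y_{e,f}$ and multiplies $\lambda$ by $t^{-2}$. So $\lambda$ is non-constant on each component of $Y_{e,f}$, and the locus $\lambda=\lambda'$ in stratum (ii) has dimension less than $2n^2$. This proves the claim. It follows that each component of $\Theta$ is a component of $\{\varepsilon=0\}$.

The class of $\Theta$ is $\bigl(c_1(\mathcal M)+(2n-3)c_1(\mathcal O_{\mathbb P}(1))\bigr)\cap[\Sigma]$, and $2n-3$ is odd. By Step 2, it remains to prove the following.

\textit{Step 4: the cycle $q_*\Theta$ is even.}
We may work over $\bar F$. Where $\Lambda\neq0$, the similitudes $ms$ and $m's'$ have different multipliers, so the kernel of $ms-m's'$ is totally isotropic. There the fibre of $\Sigma\to\mathbb P\times\RR Y$ is the whole projective space of this kernel. Hence each component of $\Theta$ is generically a union of such linear spaces of positive dimension, and its image in $\RR Y$ has codimension at least $2$. The geometric fibre of $\Theta$ over a point of codimension $2$ is thus a sum of lines
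\begin{equation}\label{lines}
\mathbb P\bigl(\ker(ms-m's')\bigr)\times\{[m:m']\},\qquad m^2\lambda\neq m'^2\lambda',
\end{equation}
with multiplicities.

Since $(m\lambda)^{-1}s=(ms)^{-1}$, the formula
\[\bigl(\ell,[m:m'],s,s'\bigr)\mapsto\bigl(s\ell,[(m\lambda)^{-1}:(m'\lambda')^{-1}],s,s'\bigr)\]
defines an involution of $\Sigma$ over $\RR Y$. It changes $\Lambda$ by a unit. It also preserves the ideal generated by the entries of the adjugate, because
\[(ms)^{-1}-(m's')^{-1}=-(ms)^{-1}(ms-m's')(m's')^{-1}.\]
So it preserves $\Theta$. It fixes the coordinate $[m:m']$ only where $m^2\lambda=m'^2\lambda'$. It therefore permutes the lines \eqref{lines} freely, preserving their multiplicities. Their total degree is even.
\end{proof}

\subsection{Vanishing of the obstruction}

\begin{proof}[Proof of Theorem \ref{key}]
Pull Lemma \ref{selfadjoint} back along the flat morphism $s:B'\to\RR Y$. By \eqref{square}, $\mathcal M$ is a square on $X\times B'$. So $\kappa(s)$ is represented modulo $2$ by an even cycle, and $r(\kappa(s))=0$ by Lemma \ref{descent}. Lemmata \ref{divisor} and \ref{homotopy} now give
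\[\dv\Nrd(\IM g)\in\dv\Phi\quad\text{on }B.\]

Each prime divisor in the complement of $B$ in $\RR(H\times V)$ is the push-forward of $Z\times(H\times V)$ for a prime divisor $Z$ on $(H\times V)_L$. So it is the divisor of the norm of an element of $L(U)^*$. By Lemma \ref{coflasque}(c), every invertible function on $B$ therefore lies in $F^*\Phi$. Thus there are $\alpha\in F^*$ and $f\in L(U)^*$ such that
\begin{equation}\label{linear}
\Nrd(\IM g)\in\alpha\cdot\N_{L(B)/F(B)}(f)\cdot\NN(F(B)).
\end{equation}

We first remove $f$. Over $L(B)$, with $(x,x')$ the generic point of $U\times U$, we have
\[\Nrd(\IM g)=(2\sqrt a)^{-2n}\Nrd(g)\Nrd(1-g^{-1}g'),\]
which lies in $\NN(L(B))$ by Lemma \ref{torus}. By \eqref{linear}, $\alpha f(x)\bar f(x')\in\NN(L(B))$. Since $U$ is unirational, it has an $L$-point at which $\bar f$ is a unit. Specializing $x'$ to this point by Lemma \ref{specialize} gives $f\in L^*\cdot\NN(L(U))$. Hence \eqref{linear} becomes
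\[\Nrd(\IM g)\in\beta\cdot\NN(F(B))\quad\text{for some }\beta\in F^*.\]

Next we remove $\beta$. The scalar $\sqrt a\in\GO^+(L)$ lifts to $H(L)$. This gives an $F$-point of $\RR(H\times V)$ at which $\IM g=1$. Specializing there shows that $\beta\in\NN(F)$. So $\Nrd(\IM g)\in\NN(F(B))$.

Finally, $F(B)$ is the function field of a smooth integral $k$-variety, namely the Weil restriction of $H\times V$ along
\[\operatorname{Spec}k[\sqrt a,a^{-1}]\to\operatorname{Spec}k[a,a^{-1}].\]
The function $\Nrd(\IM g)$ is regular on it. By Lemma \ref{coflasque}(a), every proper similitude over a quadratic extension of $k$ comes from a $k$-point of this variety. One more application of Lemma \ref{specialize} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main}, \ref{general} and \ref{norm}]
By Section 2.1 we may assume, for the last two theorems, that $k$ has characteristic $0$. Theorem \ref{key}, applied over all finite extensions of $k_j$, together with \eqref{NinSn} and Lemma \ref{quadratic}, shows that a quaternionic $G_j$ satisfies $NP$. The other factors were treated in Section 3. So $G^{sc}$ satisfies $NP$, and Lemma \ref{reduction} gives Theorem \ref{norm}. Combined with Theorem \ref{black}, the same lemma gives Theorem \ref{general}.

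A group as in Theorem \ref{main} satisfies the hypothesis of Theorem \ref{general}, and so do all its inner twists. By twisting, each non-empty fibre of the restriction map is in bijection with the kernel of the restriction map for such a twist. Hence the restriction map is injective.
\end{proof}

\end{document}
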